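\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\fM{{\mathfrak M}}
\def\one{{\mathbf 1}}
\def\va{{\mathbf a}}
\def\vc{{\mathbf c}}
\def\vj{{\mathbf j}}

\begin{document}

\title[A prime and boundedly many powers of two]{Sums of a prime and boundedly many powers of two meet every arithmetic progression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11B25, 11L07}

\begin{abstract}
We show that in every arithmetic progression of odd integers, the proportion of terms which are not the sum of a prime and $r$ powers of two is at most $C\lambda^r$, with absolute constants $C$ and $\lambda<1$. Hence for large $r$ these integers contain no infinite arithmetic progression, which answers a question of Erd\H os.
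\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Romanoff~\cite{Rom}, the sums $p+2^a$, with $p$ prime, make up a positive proportion of the odd integers. They are nevertheless absent from an entire arithmetic progression of odd integers, as Erd\H os~\cite{Erd} showed by means of covering congruences. With two powers of two there are still infinitely many odd exceptions, by a result of Crocker~\cite{Cro}. Pan~\cite{Pan} finds $x^{1-o(1)}$ of them up to $x$, and his bound has been sharpened by Ding, Sun and Zhao~\cite{DSZ}.

Erd\H os asked whether, for every $r$, there are infinitely many odd integers which are not the sum of a prime and at most $r$ powers of two, whether they have positive density, and whether they contain an infinite arithmetic progression; see~\cite[A19]{Guy}. Gallagher~\cite{Gal2} proves that their upper density tends to zero as $r\to\infty$, but this only forces the modulus of such a progression to be large. Later refinements of the method are mainly aimed at the Linnik--Goldbach problem; see~\cite{LL,PR}. For $r=1$, all such progressions come from covering systems~\cite{Sun}, and for many bases other than $2$, coverings which handle two powers are constructed in~\cite{CLTWW}.

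Here we answer the third question of Erd\H os in the negative, by proving a form of Gallagher's theorem in which nothing depends on the modulus. Let $\cS_r$ be the set of integers
$$
p+2^{a_1}+\cdots+2^{a_r},
$$
where $p$ is prime and $a_1,\ldots,a_r$ are positive integers. For even $Q\ge2$ and odd $b$, let
$$
\delta_r(b,Q)=\limsup_{x\to\infty}\frac Qx\,\#\{1\le n\le x~:~n\equiv b \bmod Q,\ n\notin\cS_r\}.
$$

\begin{theorem}\label{thm1}
There are absolute constants $C>0$ and $0<\lambda<1$ such that for all $r\ge1$, all even $Q\ge 2$ and all odd $b$, we have
$$
\delta_r(b,Q)\le C\lambda^r .
$$
\end{theorem}

Thus, as soon as $C\lambda^r<1$, the odd integers outside $\cS_r$ contain no infinite arithmetic progression. If the summand $2^0$ is also allowed, even integers are covered as well. So $O(\log(2/\varepsilon))$ powers of two suffice for all but a proportion $\varepsilon$ of any arithmetic progression.

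The first step is to rule out covering congruences.

\begin{theorem}\label{thm2}
There is an absolute constant $r_0$ such that for every odd $m\ge1$ and every integer $b$, there are positive integers $a_1,\ldots,a_{r_0}$ with
$$
\gcd\left(b-2^{a_1}-\cdots-2^{a_{r_0}},\,m\right)=1 .
$$
\end{theorem}

We do not compute $r_0$, $C$ or $\lambda$. In particular, it remains open whether one can take $r_0=2$. We explain in Section~\ref{sec:two} why this would require new information on Fermat numbers.

The proof of Theorem~\ref{thm2} uses the distortion method, which originates in the work of Hough~\cite{Hou} and was developed by Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba~\cite{BBMST}. Their theorems do not apply here. Our moduli are the orders of $2$ modulo the primes $p\mid m$, so they may repeat many times, and each prime excludes many residue classes of exponents. We control the resulting moments with sum-product estimates of Bourgain~\cite{Bou} and Shkredov~\cite{Shk}. The outcome is a measure on the admissible exponents which is spread out enough for Romanoff's second moment argument to work with constants independent of $Q$. We then combine it with the circle method, in the spirit of~\cite{Gal2}.

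The same measure gives a conditional answer to the second question of Erd\H os. By the sieve (see~\cite[Theorem~3.12]{HR}), there is an absolute constant $C_0>1$ such that
\begin{equation}\label{eq:pairs}
\begin{split}
\#\{N<n\le 2N~:~n\equiv c\bmod Q,&\ \ n\text{ and }n+h\text{ are prime}\}\\
&\le C_0\frac{QN}{\varphi(Q)^2\log^2N}\prod_{p\mid h,\ p\nmid Q}\left(1-\frac1p\right)^{-1}
\end{split}
\end{equation}
whenever $Q$ is even, $N$ is large in terms of $Q$, $1\le h\le N$ and $\gcd(c(c+h),Q)=1$. The Hardy--Littlewood conjecture, taken uniformly in $h$, predicts that every $C_0>1$ is admissible.

\begin{theorem}\label{thm3}
If every $C_0>1$ is admissible in~\eqref{eq:pairs}, then there is an $r$ such that almost all odd integers belong to $\cS_r$.
\end{theorem}

\section{Auxiliary results}

\subsection{Sums involving multiplicative orders}
The letters $p$ and $\ell$ denote primes. We write $P^+(n)$ for the largest prime factor of $n$, with $P^+(1)=1$, and $\omega(n)$ for the number of distinct prime factors. We put $e(x)=e^{2\pi ix}$. Implied constants are absolute unless a subscript indicates otherwise.

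For odd $q$, let $t_q$ be the multiplicative order of $2$ modulo $q$. Clearly $t_q>\log q$. Let $g$ be the multiplicative function, supported on squarefree integers, with $g(p)=(1-1/p)^{-4}-1$. We need a variant of Romanoff's lemma, which we prove as in Murty, Rosen and Silverman~\cite{MRS}.

\begin{lemma}\label{lem:rom}
The series $\sum_{q\text{ odd}}g(q)t_q^{-1/2}$ converges.
\end{lemma}

\begin{proof}
Every odd $q$ with $t_q\le x$ divides $M=\prod_{j\le x}(2^j-1)\le 2^{x^2}$. Hence
$$
\sum_{t_q\le x}g(q)\le\left(\frac M{\varphi(M)}\right)^4\ll(\log 2x)^4,
$$
and it remains to sum over dyadic ranges of $t_q$.
\end{proof}

\begin{lemma}\label{lem:smooth}
There is an absolute constant $A>0$ such that for $x\ge1$ and $y\ge100$,
$$
\sum_{t\ge x,\ P^+(t)\le y}\frac{2^{\omega(t)}\log 2t}{t}\ll x^{-1/\log y}(\log y)^A .
$$
\end{lemma}

\begin{proof}
Let $\eta=1/\log y$. Since $\log 2t\le(2t)^\eta/\eta$ and $1\le(t/x)^\eta$, the sum is
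$$
\ll x^{-\eta}\log y\prod_{\ell\le y}\Bigl(1+2\sum_{j\ge1}\ell^{-j(1-2\eta)}\Bigr).
$$
Here $\ell^{-(1-2\eta)}\le\min\{e^2/\ell,\,2^{-1/2}\}$, so each factor is $1+O(1/\ell)$.
\end{proof}

We call an odd prime $p$ \emph{good} if $p\le t_p^5$, and \emph{bad} otherwise. A prime with $t_p=t$ divides $2^t-1$ and is congruent to $1$ modulo $t$. Therefore, for $t\ge2$,
\begin{equation}\label{eq:count}
\#\{p~:~t_p=t\}\le t\qquad\text{and}\qquad
\sum_{p\text{ good},\ t_p=t}\frac1p\le\sum_{j\le t^4}\frac1{jt}\ll\frac{\log t}t .
\end{equation}

\subsection{Sums of elements of multiplicative subgroups}
Bourgain~\cite{Bou} proves that for every $\gamma>0$ there is $\gamma'>0$ such that every subgroup $H$ of $(\Z/q\Z)^\times$ with $|H|\ge q^\gamma$ satisfies
\begin{equation}\label{eq:bourgain}
\max_{\gcd(c,q)=1}\Bigl|\sum_{x\in H}e(cx/q)\Bigr|\ll_\gamma|H|q^{-\gamma'} .
\end{equation}
For a subgroup $H$ of $(\Z/p\Z)^\times$, let $T_n(H)$ be the number of solutions to $x_1+\cdots+x_n=x_1'+\cdots+x_n'$ with all variables in $H$. Shkredov~\cite[Theorem~12]{Shk} proves that if $k\ge2$ and $|H|$ is large in terms of $k$, then
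\begin{equation}\label{eq:shkredov}
\frac{T_{2^k}(H)}{|H|^{2^{k+1}}}\ll_k\frac{(\log|H|)^4}{p}+(\log|H|)^{4(k-1)}|H|^{-(k+7)/2}\,T_2(H).
\end{equation}

\begin{lemma}\label{lem:sp}
There is an absolute constant $r_1\ge2$ with the following property. Let $r\ge r_1$, let $x_1,\ldots,x_r$ be independent and uniformly distributed in a subgroup $H$ of $(\Z/q\Z)^\times$, with $q$ odd, and put
$$
\Pi=\max_{b}\P(x_1+\cdots+x_r\equiv b\bmod q).
$$
\begin{itemize}
\item[(i)] If $q$ is a prime or a product of two distinct primes, and for each $p\mid q$ the image of $H$ modulo $p$ has at least $p^{1/5}$ elements, then $\Pi\ll1/q$.
\item[(ii)] If $q$ is a prime and $q>|H|^5$, then $\Pi\ll|H|^{-4}$.
\end{itemize}
The implied constants do not depend on $r$.
\end{lemma}

\begin{proof}
Adding an independent summand does not increase $\Pi$, so it is enough to prove each bound for one value of $r$.

In case (i), the image of $H$ modulo any divisor $d>1$ of $q$ has at least $d^{1/10}$ elements. We apply~\eqref{eq:bourgain} to these images with $\gamma=1/10$, and take $r=\lceil1/\gamma'\rceil$. Fourier inversion gives
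$$
\Pi\le\frac1q\sum_{d\mid q}\ \sum_{\substack{c\bmod d\\ \gcd(c,d)=1}}|\E\, e(cx_1/d)|^r\ll\frac1q\sum_{d\mid q}d^{1-\gamma'r}\ll\frac1q .
$$

In case (ii) we may assume that $|H|$ is large. For $r=2^{10}$, the Cauchy--Schwarz inequality gives $\Pi\le T_{2^9}(H)/|H|^{2^{10}}$. Since $T_2(H)\le|H|^3$, the bound~\eqref{eq:shkredov} with $k=9$ shows that $\Pi\ll|H|^{-5}(\log|H|)^{32}$.
\end{proof}

\subsection{Exponential sums with powers of two}
Sums of $e(2^a\alpha)$ are very rarely close to their trivial bound, a fact which goes back to Linnik; see~\cite{Gal2,PR}. We need a version in which the exponents are split into residue classes, with a threshold that does not depend on the modulus.

Let $D\mid L$ be positive integers and let $\cI$ be a set of $L$ consecutive positive integers. Define
\begin{equation}\label{eq:G}
G_j(\alpha)=\frac DL\sum_{\substack{a\in\cI\\ a\equiv j\bmod D}}e(2^a\alpha),\qquad
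G(\alpha)=\frac1D\sum_{j\bmod D}|G_j(\alpha)|^2 .
\end{equation}

\begin{lemma}\label{lem:large}
For every $\eta>0$ there is $\lambda\in(0,1)$, depending only on $\eta$, such that the set of $\alpha\in\R/\Z$ with $G(\alpha)>\lambda$ has measure at most $8^D2^{-(1-\eta)L}$.
\end{lemma}

\begin{proof}
Suppose that $G(\alpha)>\lambda$, and write $G_j(\alpha)=|G_j(\alpha)|e(x_j)$, with indices read modulo $D$. As $|G_j|\ge|G_j|^2$, we have
$$
\sum_{a\in\cI}\bigl(1-\cos2\pi(2^a\alpha-x_a)\bigr)<(1-\lambda)L .
$$
Since $1-\cos(\pi/4)>1/4$, the point $2^a\alpha$ is within $1/8$ of $x_a$ in $\R/\Z$ for all but at most $4(1-\lambda)L$ values of $a$. Let $x_j'$ be a multiple of $1/8$ nearest to $x_j$. With the same exceptions, $2^a\alpha$ lies in the open half circle centered at $x_a'$.

Now fix one of the $8^D$ choices of $(x_j')$ and let $\alpha$ be uniformly distributed. Given $2^{a+1}\alpha$, the point $2^a\alpha$ takes two antipodal values with equal probability, and almost surely exactly one of them lies in a prescribed half circle. The events attached to larger exponents are determined by $2^{a+1}\alpha$. So the $L$ events are independent, each of probability $1/2$, and the measure in question is at most
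$$
8^D2^{-L}\sum_{i\le4(1-\lambda)L}\binom Li .
$$
The last sum is at most $2^{\eta L}$ if $\lambda$ is close enough to $1$.
\end{proof}

\subsection{Character sums over primes}
Let $N$ be a large integer. Put $\theta(n)=\log n$ if $n$ is a prime in $(N,2N]$, and $\theta(n)=0$ otherwise. For a primitive character $\chi$ of conductor $f\ge1$ and a parameter $R$, let
$$
U_\chi(\xi)=\sum_{N<n\le2N}\bigl(\theta(n)\chi(n)-\one_{f=1}\bigr)e(n\xi),\qquad
J_\chi=\Bigl(\int_{-R/N}^{R/N}|U_\chi(\xi)|^2d\xi\Bigr)^{1/2}.
$$

We use two results on the nontrivial zeros $\beta+i\gamma$ of the functions $L(s,\chi)$. By Gallagher~\cite[Theorem~6]{Gal1}, there is an absolute constant $c_1\ge1$ such that for $T\ge2$ and $0\le\sigma\le1$, the primitive characters of conductor at most $T$ have in total
\begin{equation}\label{eq:logfree}
O\bigl(T^{c_1(1-\sigma)}\bigr)
\end{equation}
zeros with $\beta\ge\sigma$ and $|\gamma|\le T$. By Iwaniec~\cite[Theorem~2]{Iwa}, every zero, other than a real zero belonging to a real character, satisfies
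\begin{equation}\label{eq:iwaniec}
\frac1{1-\beta}\ll\sum_{p\mid f}\log p+(\cL\log2\cL)^{3/4},\qquad\cL=\log\bigl(f(|\gamma|+3)\bigr).
\end{equation}

\begin{lemma}\label{lem:chars}
Let $\kappa=1/(8c_1)$ and $R=N^\kappa$. The sum of $J_\chi$ over all primitive characters of conductor $f\le R$ is $O(N^{1/2})$. For fixed $Y$, the characters for which the odd part of $f$ is at most $Y$ contribute $o(N^{1/2})$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $T=R^4\le N^{1/2}$, and let $Z_\chi=\sum_{|\gamma|\le T}N^{\beta-1}$, summed over the nontrivial zeros of $L(s,\chi)$. For any interval $I\subseteq(N,2N]$ of length at most $N/2R$, the explicit formula~\cite[Chapters~17 and~19]{Dav} gives
$$
\sum_{n\in I}\bigl(\theta(n)\chi(n)-\one_{f=1}\bigr)\ll\frac NRZ_\chi+\frac NT\log^2N .
$$
Gallagher's lemma~\cite[Lemma~1]{Gal1} states that for any finite sequence $(c_n)$,
$$
\int_{-R/N}^{R/N}\Bigl|\sum_nc_ne(n\xi)\Bigr|^2d\xi\ll\frac{R^2}{N^2}\int_{\R}\Bigl|\sum_{x<n\le x+N/2R}c_n\Bigr|^2dx .
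$$
Hence $J_\chi\ll N^{1/2}(Z_\chi+R^{-3}\log^2N)$. There are at most $R^2$ characters, so the second term contributes $o(N^{1/2})$ in total.

As $T^{c_1}=N^{1/2}$, it follows from~\eqref{eq:logfree} that there are $O(e^{j/2})$ zeros with $j\le(1-\beta)\log N<j+1$. They contribute $O(e^{-j/2})$ to $\sum_\chi Z_\chi$. Summing over $j\ge0$ proves the first assertion.

Only finitely many real primitive characters have a conductor with odd part at most $Y$, so their real zeros are bounded away from $1$. Together with~\eqref{eq:iwaniec}, this shows that $(1-\beta)\log N\to\infty$ uniformly over all zeros relevant to the second assertion. Thus only a tail of the series $\sum_j e^{-j/2}$ occurs.
\end{proof}

\section{The local problem}

For $\va=(a_1,\ldots,a_r)$, write $s(\va)=2^{a_1}+\cdots+2^{a_r}$. Modulo an odd $q$, this depends only on $\va$ modulo $t_q$. We prove the following stronger form of Theorem~\ref{thm2}.

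\begin{theorem}\label{thm:measure}
There are absolute constants $r_0\ge2$ and $K$ with the following property. For any odd $m\ge1$ and any integer $b$, there is a probability measure $w$ on $(\Z/D\Z)^{r_0}$, where $D=t_m$, such that $\gcd(b-s(\va),m)=1$ for all $\va$ in its support, and
\begin{equation}\label{eq:spread}
w(\{\va~:~\va\equiv\vc\bmod d\})\le K\,2^{\omega(d)}d^{-r_0}\qquad(d\mid D,\ \vc\in\Z^{r_0}).
\end{equation}
\end{theorem}

Let $y$ be a large constant and let $r\ge r_1$. No implied constant in this section depends on $y$ or $r$, so we are free to choose first $y$ and then $r$.

Let $\P$ and $\E$ refer to the uniform measure on $X=(\Z/D\Z)^r$. For $p\mid m$, put
$$
B_p=\{\va\in X~:~s(\va)\equiv b\bmod p\}.
$$
By Lemma~\ref{lem:sp},
\begin{equation}\label{eq:Bp}
\P(B_p)\ll1/p\quad\text{if $p$ is good},\qquad\P(B_p)\ll t_p^{-4}\quad\text{if $p$ is bad}.
\end{equation}
The Chinese remainder theorem writes $X$ as a product with one component for each prime $\ell\mid D$. We remove the sets $B_p$ in increasing order of $P^+(t_p)$.

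\subsection{Orders without large prime factors}
Let $U$ be the set of $\va\in X$ which lie in no $B_p$ with $P^+(t_p)\le y$. Put $z=\exp((\log y)^2)$, and let $M$ be the product of the odd primes up to $z$.

The subgroup generated by $2$ modulo $M$ contains both $1$ and $2$. So the nontrivial additive Fourier coefficients of its uniform measure have modulus less than $1$. We can therefore fix $r=r_0\ge r_1$, depending only on $y$, such that a sum of $r$ independent uniform elements of this subgroup takes each value modulo $M$ with probability at least $1/(2M)$. Reducing modulo $\gcd(m,M)$, we see that $\va$ avoids all $B_p$ with $p\le z$ with probability at least
$$
\frac{\varphi(M)}{2M}\gg\frac1{\log z}=\frac1{(\log y)^2}.
$$

By~\eqref{eq:count} and~\eqref{eq:Bp}, the bad primes $p>z$ remove a set of measure
$$
\ll\sum_{t>\log z}t^{-3}\ll(\log y)^{-4}.
$$
A good prime $p>z$ has $t_p>z^{1/5}$. By~\eqref{eq:count}, \eqref{eq:Bp} and Lemma~\ref{lem:smooth}, those with $P^+(t_p)\le y$ remove a set of measure $O(y^{-1/5}(\log y)^A)$. Hence, for large $y$,
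\begin{equation}\label{eq:U}
\P(U)\ge(\log y)^{-3}.
\end{equation}

\subsection{Orders with a large prime factor}
Let $\ell_1<\cdots<\ell_J$ be the prime factors of $D$ which exceed $y$. Let $C_j$ be the union of the sets $B_p$ with $P^+(t_p)=\ell_j$, and let $\alpha_j$ be the average of $\one_{C_j}$ over the $\ell_j$-component. Define functions on $X$ by
$$
w_0=\frac{\one_U}{\P(U)},\qquad w_j=w_{j-1}u_j,\qquad
u_j=\begin{cases}(1-\one_{C_j})/(1-\alpha_j)&\text{if }\alpha_j\le1/2,\\ 0&\text{otherwise}.\end{cases}
$$
Then $w_J$ vanishes on every $B_p$. The function $w_0$ depends only on the components with $\ell\le y$, and $u_j$ depends only on those with $\ell\le\ell_j$. Moreover $0\le u_j\le2$, and the average of $u_j$ over the $\ell_j$-component is $\one_{\alpha_j\le1/2}$.

If $d\mid D$ and $\psi\ge0$ depends only on $\va$ modulo $d$, then
\begin{equation}\label{eq:dist}
\E(w_j\psi)\le(\log y)^3\,2^{\omega(d)}\,\E\psi\qquad(0\le j\le J).
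\end{equation}
Indeed, we bound $w_0$ by~\eqref{eq:U}, and we bound each $u_i$ with $\ell_i\mid d$ by $2$. The other factors $u_i$ are then removed in decreasing order of $i$, by averaging over the $\ell_i$-component, on which neither $\psi$ nor the earlier factors depend.

Thus it is enough to show that $\E w_J\ge1/2$. The measure with density $w_J/\E w_J$ then satisfies~\eqref{eq:spread} with $K=2(\log y)^3$.

Fix $j$ and write $\ell=\ell_j$. For $p\mid m$ with $P^+(t_p)=\ell$, let $\beta_p$ be the average of $\one_{B_p}$ over the $\ell$-component. It depends only on $\va$ modulo $t_p$. Since $\alpha_j\le\sum_p\beta_p$, we have
\begin{equation}\label{eq:loss}
\begin{split}
\E w_{j-1}-\E w_j&=\E\bigl(w_{j-1}\one_{\alpha_j>1/2}\bigr)\\
&\le4\sum_{p\text{ bad}}\E(w_{j-1}\beta_p)+16\sum_{p,p'\text{ good}}\E(w_{j-1}\beta_p\beta_{p'}).
\end{split}
\end{equation}
By~\eqref{eq:count}, \eqref{eq:Bp} and~\eqref{eq:dist}, the bad primes contribute, for all $j$ together,
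$$
\ll(\log y)^3\sum_{t>y}2^{\omega(t)}t^{-3}\ll\frac{(\log y)^3}y .
$$

Now let $p$ be good. Once $a_2,\ldots,a_r$ are given, the condition $\va\in B_p$ confines $a_1$ to at most one class modulo $t_p$, and so to at most one class modulo $\ell$. Hence $\beta_p\le1/\ell$, and
$$
\E\beta_p^2\le\frac{\P(B_p)}\ell\ll\frac1{\ell p}.
$$

Next, let $p\ne p'$ be good, and let $\va'$ be obtained from $\va$ by resampling its $\ell$-component. The pairs $(a_i,a_i')$ are independent and uniform in a subgroup of $(\Z/D\Z)^2$ which projects onto both factors. So the pairs
$$
(2^{a_i}\bmod p,\ 2^{a_i'}\bmod p')
$$
are independent and uniform in a subgroup of $(\Z/pp'\Z)^\times$, whose images modulo $p$ and $p'$ have $t_p$ and $t_{p'}$ elements. Lemma~\ref{lem:sp}(i) gives
$$
\E(\beta_p\beta_{p'})=\P(\va\in B_p,\ \va'\in B_{p'})\ll\frac1{pp'}.
$$

By~\eqref{eq:dist} with $d=\operatorname{lcm}(t_p,t_{p'})$, the last sum in~\eqref{eq:loss} is therefore $O\bigl((\log y)^3(\Sigma_\ell^2+\Sigma_\ell/\ell)\bigr)$, where
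$$
\Sigma_\ell=\sum_{\substack{p\text{ good}\\P^+(t_p)=\ell}}\frac{2^{\omega(t_p)}}p
\ll\frac{\log\ell}\ell\sum_{P^+(t)\le\ell}\frac{2^{\omega(t)}\log2t}t\ll\frac{(\log\ell)^{A+1}}\ell .
$$
Here we have written $t_p=\ell t$ and used~\eqref{eq:count} and Lemma~\ref{lem:smooth}. Summing~\eqref{eq:loss} over $j$, we obtain
$$
1-\E w_J\ll\frac{(\log y)^{2A+5}}y .
$$
So $\E w_J\ge1/2$ if $y$ is a sufficiently large absolute constant. This proves Theorem~\ref{thm:measure}, and with it Theorem~\ref{thm2}.

\subsection{Two powers of two}\label{sec:two}
The relevance of the Fermat numbers $2^{2^j}+1$ to this case is well known; see~\cite{Cro,GS}. We observe that Theorem~\ref{thm2} with $r_0=2$ would imply
\begin{equation}\label{eq:fermat}
\sum_{0\le j<J}\frac{\omega(2^{2^j}+1)-1}{2^{j+1}}<1\qquad\text{for all }J .
\end{equation}
To our knowledge, these sums are not even known to be bounded.

Suppose that~\eqref{eq:fermat} fails for some $J$. For each $j<J$, choose one prime factor of $2^{2^j}+1$ and require it to divide $b$. As in~\cite{Cro}, one of these primes divides $b-2^{a_1}-2^{a_2}$ unless $a_1\equiv a_2\bmod2^J$. For the remaining prime factors $p$ of these Fermat numbers, the orders $t_p=2^{j+1}$ are powers of two with reciprocal sum at least $1$. So there are classes $c_p\bmod t_p$ which cover $\Z$, and the conditions $b\equiv2^{c_p+1}\bmod p$ dispose of all pairs with $a_1\equiv a_2\bmod 2^J$.

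\section{The density bounds}

\subsection{Random sums of powers of two}
Let $y\ge2$ be a new parameter. Until the last step of the proof, we assume that $Q$ is divisible by all primes $p\le y$. Write $Q=2^vm$ with $m$ odd, and let $D=t_m$. The notation $o(1)$ refers to $N\to\infty$, with $Q$ and the other parameters fixed.

Let $R=N^\kappa$ be as in Lemma~\ref{lem:chars}, and put $\eta=\kappa/4$. Let $L$ be the largest multiple of $D$ with $2^L\le N^{1-\eta}$, and let
$$
\cI=\{v+1,\ldots,v+L\}.
$$

For each odd class $u$ modulo $Q$, we define a random integer $\sigma_u$ as follows. First choose $r_0$ residue classes modulo $D$ according to the measure of Theorem~\ref{thm:measure}, with $b=u$. Then choose $a_1,\ldots,a_{r_0}$ independently, each uniformly among the $L/D$ elements of $\cI$ in its class. Put $\sigma_u=s(\va)$. Then
$$
\gcd(u-\sigma_u,Q)=1\qquad\text{and}\qquad0<\sigma_u\ll_QN^{1-\eta}.
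$$
Let $\sigma_u'$ be an independent copy of $\sigma_u$, and write
$$
h=\sigma_u-\sigma_u',\qquad\varpi(q)=\P(q\mid h).
$$
Finally, for $z\ge2$, put $F_z(0)=1$ and
$$
F_z(h)=\prod_{p\mid h,\ p>z}\left(1-\frac1p\right)^{-1}\qquad(h\ne0).
$$

\begin{lemma}\label{lem:h}
For $N$ large in terms of $Q$, we have
\begin{equation}\label{eq:varpi}
\P(h=0)\ll_QL^{-2}\qquad\text{and}\qquad\varpi(q)\ll t_q^{-1/2}+DL^{-1/2}\quad(q\text{ odd}).
\end{equation}
Furthermore, there is a function $\rho(z)$, independent of $Q$ and $u$ and tending to $0$ as $z\to\infty$, such that for each fixed $z\ge2$,
\begin{equation}\label{eq:moment}
\E F_z(h)^4\le1+\rho(z)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
If $n$ is a sum of $r_0$ powers of two, the largest of them lies in $[n/r_0,n]$. By induction, $n$ has $O(1)$ such representations. Each vector of exponents has probability at most $(D/L)^{r_0}$, which gives the bound for $\P(h=0)$.

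Let $t=t_q$, and suppose first that $t\le L^{1/2}$. Put $d=\gcd(t,D)$, so that $\operatorname{lcm}(t,D)=tD/d\le L$. Given its class modulo $D$, an exponent falls into a prescribed class modulo $t$ with probability at most $2d/t$, and only if the two classes agree modulo $d$. By~\eqref{eq:spread}, each class of $\va$ modulo $t$ has probability at most
$$
K2^{\omega(d)}d^{-r_0}(2d/t)^{r_0}\ll2^{\omega(t)}t^{-r_0}.
$$
Given $\sigma_u'$, the condition $q\mid h$ allows at most $t^{r_0-1}$ of these classes. So $\varpi(q)\ll2^{\omega(t)}/t\ll t^{-1/2}$.

If $t>L^{1/2}$, we condition on everything except the choice of $a_1$ within its class modulo $D$. At most $L/t+1\le2L^{1/2}$ of the $L/D$ choices give $q\mid h$. This proves~\eqref{eq:varpi}.

If $h\ne0$, it has $O_Q(L/\log L)$ prime factors exceeding $L$, and they contribute a factor $1+o(1)$ to $F_z(h)^4$. The remaining factor equals $\sum g(q)$, taken over the divisors $q$ of $h$ with all prime factors in $(z,L]$. By~\eqref{eq:varpi}, the mean of this sum is at most
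$$
1+O\Bigl(\sum_{q>z,\ q\text{ odd}}g(q)t_q^{-1/2}\Bigr)+O\bigl(DL^{-1/2}(\log L)^4\bigr).
$$
Now~\eqref{eq:moment} follows from Lemma~\ref{lem:rom}.
\end{proof}

\subsection{The second moment}
For a finitely supported function $\psi$ on $\Z$, let
$$
\|\psi\|^2=\frac QN\sum_n|\psi(n)|^2,\qquad\widehat\psi(\alpha)=\sum_n\psi(n)e(n\alpha),
$$
and
$$
A_u\psi(n)=\one_{n\equiv u\bmod Q}\,\frac{\varphi(Q)}Q\,\E\psi(n-\sigma_u).
$$
Let $I_u$ be the indicator function of the integers $n\equiv u\bmod Q$ in $(N,2N]$, and put
$$
\Phi_u=A_u\theta-I_u .
$$
For fixed $z\ge Q$, let $W$ be the product of the primes up to $z$. We compare $\theta$ with the function $\theta_z$ which equals $W/\varphi(W)$ on the integers in $(N,2N]$ coprime to $W$, and vanishes elsewhere.

\begin{lemma}\label{lem:second}
If $C_0$ is admissible in~\eqref{eq:pairs}, then
$$
\|\Phi_u\|^2\le C_0(1+\rho(y))-1+o(1).
$$
We also have $\|A_u\theta_z-I_u\|^2\le\rho(y)+o(1)$.
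\end{lemma}

\begin{proof}
Expanding the square gives
$$
\|A_u\theta\|^2=\frac{\varphi(Q)^2}{QN}\,\E\sum_{n\equiv u\bmod Q}\theta(n-\sigma_u)\theta(n-\sigma_u').
$$
The event $h=0$ contributes $O_Q(L^{-2}\log N)=o(1)$. Otherwise we apply~\eqref{eq:pairs} with shift $|h|$. The product there is at most $F_y(h)$, since all primes up to $y$ divide $Q$. So~\eqref{eq:moment} gives
$$
\|A_u\theta\|^2\le C_0(1+\rho(y))+o(1).
$$
Clearly $\|I_u\|^2=1+o(1)$. As $u-\sigma_u$ is coprime to $Q$ and $\sigma_u\ll_Q N^{1-\eta}$, the prime number theorem for progressions modulo $Q$ shows that the inner product of $A_u\theta$ and $I_u$ is $1+o(1)$. This proves the first bound.

The second is proved in the same way, with $1$ in place of $C_0$. Indeed, if $\gcd(c(c+h),Q)=1$ and $h\ne0$, then by the Chinese remainder theorem
\begin{align*}
\frac{\varphi(Q)^2}{QN}\sum_{n\equiv c\bmod Q}\theta_z(n)\theta_z(n+h)
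&\le\prod_{p\le z,\ p\nmid Q}\frac{1-(2-\one_{p\mid h})/p}{(1-1/p)^2}+o(1)\\
&\le F_y(h)+o(1),
\end{align*}
uniformly in $h$.
\end{proof}

\subsection{Small sets of frequencies}
We now show that $\widehat\Phi_u$ has little mass on any set of very small measure.

\begin{lemma}\label{lem:small}
If $\cE\subseteq\R/\Z$ has measure $O_Q(R^{1/2}/N)$, then
$$
\frac QN\int_{\cE}|\widehat\Phi_u(\alpha)|^2d\alpha\le\rho(y)+o(1).
$$
\end{lemma}

\begin{proof}
Let $\Delta=\theta-\theta_z$ and $\nu(\alpha)=\E\,e(\alpha\sigma_u)$. Then $\Phi_u=(A_u\theta_z-I_u)+A_u\Delta$, and
$$
\widehat{A_u\Delta}(\alpha)=\frac{\varphi(Q)}{Q^2}\sum_{j\bmod Q}e(-ju/Q)\,(\widehat\Delta\nu)(\alpha+j/Q).
$$
Let $\cE'$ be the union of the sets $\cE+j/Q$. We show that
\begin{equation}\label{eq:goal}
\int_{\cE'}|\widehat\Delta(\alpha)\nu(\alpha)|^2d\alpha\ll\bigl(\rho(z)^{1/2}+o(1)\bigr)N .
\end{equation}
Since $\Phi_u$ does not depend on $z$, the lemma then follows from Lemma~\ref{lem:second}, Parseval's identity and the triangle inequality, on letting $z\to\infty$ after $N\to\infty$.

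Put $V(\xi)=\sum_{N<n\le2N}e(n\xi)$. Expanding $\theta_z$ in Ramanujan sums gives
\begin{equation}\label{eq:thetaz}
\widehat\theta_z(\alpha)=\sum_{q\mid W}\frac{\mu(q)}{\varphi(q)}\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}V(\alpha-a/q).
\end{equation}
Let $\fM$ be the set of $\alpha=a/q+\xi$ with $q\le R$, $\gcd(a,q)=1$ and $|\xi|\le R/N$.

If $\alpha\notin\fM$, Dirichlet's theorem gives a reduced fraction $a/q$ with $R<q\le N/R$ and $|\alpha-a/q|\le q^{-2}$. By Vinogradov's estimate~\cite[Chapter~25]{Dav},
$$
\widehat\theta(\alpha)\ll\bigl(Nq^{-1/2}+N^{4/5}+(Nq)^{1/2}\bigr)\log^4N\ll NR^{-1/2}\log^4N .
$$
Also $\widehat\theta_z(\alpha)\ll_zN/R$, by~\eqref{eq:thetaz}. So $\cE'\setminus\fM$ contributes $O_{Q,z}(NR^{-1/2}\log^8N)=o(N)$ to~\eqref{eq:goal}.

On $\fM$ we expand $e(an/q)$ in Dirichlet characters and pass to primitive ones, as in Montgomery and Vaughan~\cite{MV}. Together with~\eqref{eq:thetaz}, this yields
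\begin{equation}\label{eq:expand}
\widehat\Delta(a/q+\xi)=\one_{q\nmid W}\frac{\mu(q)}{\varphi(q)}V(\xi)+\sum_\chi c_\chi(a,q)U_\chi(\xi)+O_z(R),
\end{equation}
where $\chi$ runs over the primitive characters of conductor $f\le R$. By the standard evaluation of Gauss sums, $c_\chi(a,q)=0$ unless $q=fd$ with $d$ squarefree and coprime to $f$, and in that case $|c_\chi(a,q)|=f^{1/2}/\varphi(q)$.

For every $\xi$, we have
$$
\sum_{a\bmod q}|\nu(a/q+\xi)|^2=q\,\E\bigl(\one_{q\mid h}\,e(h\xi)\bigr)\le q\varpi(q).
$$
Moreover $\int_0^1|V|^2=N$, and $\fM$ has measure $O(R^3/N)$. Applying Minkowski's inequality to~\eqref{eq:expand}, we get
\begin{equation}\label{eq:mink}
\Bigl(\int_\fM|\widehat\Delta\nu|^2\Bigr)^{1/2}\le(NS)^{1/2}+\sum_\chi J_\chi B(f)^{1/2}+o(N^{1/2}),
\end{equation}
where
$$
S=\sum_{\substack{q\le R\\ q\nmid W}}\frac{\mu^2(q)q}{\varphi(q)^2}\varpi(q),\qquad
B(f)=\frac{f^2}{\varphi(f)^2}\sum_{\substack{d\le R\\ \gcd(d,f)=1}}\frac{\mu^2(d)d}{\varphi(d)^2}\varpi(fd).
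$$

We regard $S$ and $B(f)$ as expectations of sums over divisors of $h$. The event $h=0$ contributes $O_Q(L^{-2}\log N(\log\log N)^2)=o(1)$ to each of them. For $h\ne0$, we use
$$
1+\frac p{(p-1)^2}\le\left(1-\frac1p\right)^{-2},
$$
and note that a squarefree $q\nmid W$ has a prime factor exceeding $z$. This gives
\begin{align*}
S&\le4\,\E\bigl(F_2(h)^2(F_z(h)^2-1)\bigr)+o(1),\\
B(f)&\le4\,\E\bigl(F_2(h)^2\one_{f\mid h}\bigr)+o(1).
\end{align*}
Let $f'$ be the odd part of $f$. Since $(F_z^2-1)^2\le F_z^4-1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:h} show that
$$
S\ll\rho(z)^{1/2}+o(1),\qquad B(f)\ll\varpi(f')^{1/2}+o(1)\ll t_{f'}^{-1/4}+o(1),
$$
uniformly in $f\le R$.

Finally, fix $Y\ge2$. By Lemma~\ref{lem:chars}, the characters with $f'\le Y$ contribute $o(N^{1/2})$ to~\eqref{eq:mink}. For the others $t_{f'}>\log Y$, so they contribute
$$
\ll\bigl((\log Y)^{-1/8}+o(1)\bigr)N^{1/2}.
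$$
As $Y$ is arbitrary, the whole sum over $\chi$ is $o(N^{1/2})$. This proves~\eqref{eq:goal}.
\end{proof}

\subsection{The unconditional bound}
We now prove Theorem~\ref{thm1}. Let $\lambda$ be given by Lemma~\ref{lem:large} for $\eta=\kappa/4$, so that $\lambda$ is an absolute constant. With $G$ as in~\eqref{eq:G}, the set $\cE=\{\alpha~:~G(\alpha)>\lambda\}$ has measure
$$
\ll_QN^{-(1-\eta)^2}\le N^{-1+2\eta}=R^{1/2}/N .
$$

Let $r=r_0+k$ with $k\ge1$. Choose $c_1,\ldots,c_k$ independently and uniformly in $\cI$, and put $\tau=2^{c_1}+\cdots+2^{c_k}$. Consider
$$
\Psi(n)=\E\,\Phi_{b-\tau}(n-\tau).
$$
If $n\notin\cS_r$, then $A_{b-\tau}\theta(n-\tau)=0$ for every $\tau$. Also, $I_{b-\tau}(n-\tau)=1$ for every $\tau$, for all but $o(N)$ of the integers $n\equiv b\bmod Q$ in $(N,2N]$. When both hold, $\Psi(n)=-1$. Therefore
\begin{equation}\label{eq:exc}
\frac QN\,\#\{N<n\le2N~:~n\equiv b\bmod Q,\ n\notin\cS_r\}\le\|\Psi\|^2+o(1).
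\end{equation}

Since $2^v\mid\tau$ and $D=t_m$, the class of $b-\tau$ modulo $Q$ depends only on the class $\vj=(j_1,\ldots,j_k)$ of $(c_1,\ldots,c_k)$ modulo $D$. Calling it $u(\vj)$, we have
$$
\widehat\Psi(\alpha)=\frac1{D^k}\sum_{\vj}\widehat\Phi_{u(\vj)}(\alpha)\,G_{j_1}(\alpha)\cdots G_{j_k}(\alpha).
$$
By the Cauchy--Schwarz inequality,
$$
|\widehat\Psi(\alpha)|^2\le G(\alpha)^k\,\frac1{D^k}\sum_{\vj}|\widehat\Phi_{u(\vj)}(\alpha)|^2 .
$$
We integrate this, using $G\le\lambda$ and Lemma~\ref{lem:second} outside $\cE$, and $G\le1$ and Lemma~\ref{lem:small} on $\cE$. The result is
$$
\|\Psi\|^2\le C_0(1+\rho(y))\lambda^k+\rho(y)+o(1).
$$
Summing~\eqref{eq:exc} over dyadic intervals, we find that
\begin{equation}\label{eq:final}
\delta_r(b,Q)\le C_0(1+\rho(y))\lambda^{r-r_0}+\rho(y)
\end{equation}
whenever $Q$ is divisible by all primes up to $y$.

For an arbitrary even $Q$, we split the progression into classes modulo $Q\prod_{p\le y}p$. As~\eqref{eq:final} holds in each of them, it holds for $\delta_r(b,Q)$ too. Letting $y\to\infty$ gives
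$$
\delta_r(b,Q)\le C_0\lambda^{r-r_0}.
$$
This is trivially true for $r\le r_0$, so Theorem~\ref{thm1} follows with $C=C_0\lambda^{-r_0}$.

\subsection{The conditional bound}
For Theorem~\ref{thm3}, we take $r=r_0$ and $Q=\prod_{p\le y}p$. If $n\equiv u\bmod Q$ lies in $(N,2N]$ and $n\notin\cS_{r_0}$, then $\Phi_u(n)=-1$. Hence Lemma~\ref{lem:second} gives
$$
\delta_{r_0}(1,2)\le\max_{u\text{ odd}}\delta_{r_0}(u,Q)\le C_0(1+\rho(y))-1
$$
for every admissible $C_0$. Letting $C_0\to1$ and $y\to\infty$, we obtain $\delta_{r_0}(1,2)=0$.

\end{document}
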